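\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,parskip}
\usepackage{algorithm,algorithmic}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nnz}{\mathrm{nnz}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\wO}{\widetilde{O}}
\newcommand{\algo}{\textup{\texttt{LAMPS}}}
\newcommand{\probe}{\textup{\texttt{Probe}}}
\newcommand{\ins}{\textup{\texttt{Insert}}}
\newcommand{\reb}{\textup{\texttt{Rebalance}}}
\newcommand{\defin}{\textup{\textsc{definite}}}
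\newcommand{\cmt}[1]{\hfill{\footnotesize\texttt{// #1}}}

\title{Sparse Semidefinite Programming in Cubic Time\\ via Landmark Newton Iterations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the cost of solving, to high accuracy, a semidefinite program with $m$ constraints on $n\times n$ matrices whose constraint matrices have $\nnz$ non-zero entries in total. Interior-point methods for this task must form an expensive Hessian. Cutting-plane methods avoid that Hessian, but they factor an $n\times n$ matrix in each of their $\wO(m)$ iterations. We give a randomized algorithm that does neither and runs in $\wO(m\cdot\nnz+m^3+n^3)$ arithmetic operations, without fast matrix multiplication. For $m=\Theta(n)$ and $\nnz=O(n^2)$ this is $\wO(n^3)$, whereas the general bounds of Lee, Sidford and Wong and of Jiang et al.\ give $\wO(n^{\omega+1})$ and $\wO(n^{3.5})$. The algorithm builds on the idea, used by Gatmiry and Mhammedi in online learning, of taking Newton steps with a barrier Hessian that is frozen at a landmark. We keep a matrix landmark for the inverse slack, and we show that whenever it is out of date, either a low-rank correction or a new cut raises a bounded potential by a constant.
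\end{abstract}

\section{Introduction}\label{sec:intro}

A semidefinite program (SDP) is specified by symmetric matrices $C,A_1,\dots,A_m\in\R^{n\times n}$ and numbers $b_1,\dots,b_m$, and asks for
\begin{equation}\label{eq:sdp}
\OPT=\max\big\{\ip{C}{X}\;:\;\ip{A_j}{X}=b_j\ \text{ for all } j\in[m],\ \ X\succeq0\big\}.
\end{equation}
We write $\nnz$ for the total number of non-zero entries of $A_1,\dots,A_m$; the cost matrix $C$ may be dense. Our concern is the \emph{high-accuracy} regime, in which the running time may depend only polylogarithmically on the error $\eps$. The question we address is whether a sparse SDP with about $n$ constraints can be solved in this regime in $\wO(n^3)$ operations, which is roughly the cost of one Gaussian elimination.

For linear programs, the corresponding question was answered in the 1980s. Karmarkar \cite{Kar84} observed that an interior-point method can work with an outdated Hessian and repair it by occasional rank-one updates, and this led to the cubic algorithms of Gonzaga \cite{Gon89} and Vaidya \cite{Vai90}. Alizadeh \cite{Ali95} pointed out that it is not clear how to carry this amortization over to SDPs. One obstacle is that a rank-one change of the slack matrix can change the Hessian of the log-determinant barrier by a matrix of rank about $n$. Cutting-plane methods do not use this Hessian, but they solve a possibly ill-conditioned $n\times n$ eigenvalue problem in every iteration. With $\omega$ the exponent of matrix multiplication, the two approaches have led to the general bounds
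\begin{align}
&\wO\big(m\,(\nnz+m^2+n^\omega)\big) &&\text{\cite{LSW15,JLSW20}},\label{eq:cp}\\
&\wO\big(\sqrt n\,(mn^2+m^\omega+n^\omega)\big) &&\text{\cite{JKLPS20}},\label{eq:ipm}\\
&\wO\big(\sqrt n\,(m^2+n^4)+m^\omega+n^{2\omega}\big) &&\text{\cite{HJSTZ22}}.\label{eq:tall}
\end{align}
Suppose that $m=\Theta(n)$ and $\nnz=O(n^2)$, so that the input is no larger than the matrix being sought. The best of these bounds is then $\wO(n^{\omega+1})$. This is $n^{3.372}$ for the value of $\omega$ in \cite{ADV25}, and $n^{3.25+o(1)}$ for the recently announced bound $\omega\le9/4$ \cite{OAI26}. It is cubic only if $\omega=2$.

\paragraph{Contributions.}
We answer the question affirmatively. Our algorithm, the LAndmark Method for Positive Semidefinite programs (\algo), solves \eqref{eq:sdp} to accuracy $\eps$ with high probability in
\begin{equation}\label{eq:ours}
\wO\big(m\cdot\nnz+m^3+n^3\big)
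\end{equation}
operations (Theorem~\ref{thm:main} and Corollary~\ref{cor:sdp}). The dependence on the accuracy is $\log(1/\eps)$, up to a $\log\log(1/\eps)$ factor. In comparison with \eqref{eq:cp}, the $m$ eigenvalue computations are replaced by a single additive $n^3$ term, and for $m\ge n$ the bound is simply $\wO(m(\nnz+m^2))$. The main loop uses only matrix-vector products and rank-one updates. To our knowledge, \eqref{eq:ours} is the first cubic bound for general SDPs with $m=\Theta(n)$ and $\nnz=O(n^2)$. It also lowers the cost of the Max-Cut relaxation, in classical arithmetic, from $\wO(n^{3.5})$ to $\wO(n^3)$.

The starting point is the \texttt{BARONS} algorithm of Gatmiry and Mhammedi \cite{GM23} for online convex optimization. It follows the minimizer of a changing barrier-regularized objective by Newton steps that use the Hessian at a \emph{landmark}, and it recomputes that Hessian only when the iterate leaves a constant-size neighborhood of the landmark. We cannot afford to recompute a Hessian, so we refresh landmarks one direction at a time and pay for every refresh from a potential. There is a scalar landmark for each of $O(m)$ cuts, and a matrix landmark $X$ for the inverse of the slack matrix $S$.

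The main new ingredient is a dichotomy for the matrix landmark. If $X\approx S^{-1}$, then $S$ is positive definite and the objective can be improved. Otherwise, a few steps of the power method expose a direction $u$ in which $X$ is wrong. Either correcting $X$ along $u$ disturbs the dual solution only slightly, in which case the correction makes progress, or it disturbs it a lot. The latter can happen only if the boundary of the constraint $u^\top Su\ge0$ is close to the current point or the constraint is violated, and then adding it as a cut makes progress. The algorithm thus never has to find a violated constraint.

Like the bounds \eqref{eq:cp}--\eqref{eq:tall}, ours counts exact arithmetic operations; we do not analyze bit complexity. It does not improve on \eqref{eq:ipm} for dense constraint matrices. The constants in our analysis are very large, and we make no claim about practical performance.

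\paragraph{Related works.}
Polynomial-time interior-point methods for SDPs are due to Nesterov and Nemirovskii \cite{NN94} and Alizadeh \cite{Ali95}. The closest precursor of our matrix landmark is the approximate slack matrix of \cite{JKLPS20}, which is also maintained by low-rank updates. There it serves to update the barrier Hessian by fast rectangular matrix multiplication, at an amortized cost of at least $mn^2$ per iteration. A very recent preprint of Song and Zhang \cite{SZ26} develops a matrix version of the Lee--Sidford barrier and derives faster SDP algorithms from it, using fast linear algebra and sketching. We have not compared \eqref{eq:ours} with their bounds regime by regime. First-order methods such as \cite{AK07} have cheap iterations, but their cost is polynomial in $1/\eps$.

Cutting-plane methods were applied to SDPs in \cite{KM03,LSW15}, and aggregated positive semidefinite cuts appear in the spectral bundle method \cite{HR00}. These cutting-plane methods treat the eigenvalue computation as a black box. Our matrix step needs access to the multipliers of the cuts, so we manage the cuts ourselves and prove everything we need about them. For this we draw on several known ideas. Discarding cuts of small leverage is due to Vaidya \cite{Vai96}. Our weights are regularized $\ell_1$ Lewis weights, which are closely tied to the method of inscribed ellipsoids \cite{TKE88}, and we control them with the contraction argument of Cohen and Peng \cite{CP15}. The same self-normalized rank-one terms occur in \cite{CGG26}. Charging rank-one updates to a potential function goes back at least to \cite{AB92}, and stopping a step at the first coordinate that reaches a threshold is familiar from active-set methods \cite{LH74}.

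Finally, Dunagan and Harvey \cite{DH07} solve linear systems by a method that, in each step, either makes progress or improves a preconditioner by a rank-one update. Vladu \cite{Vla23} extended this to interior-point methods with a gradient oracle. Our dichotomy is of the same kind, but it does not need the gradient of the log-determinant barrier, which would itself require a matrix inversion.

\paragraph{Outline.}
Section~\ref{sec:prelim} sets up an eigenvalue problem to which \eqref{eq:sdp} reduces. Section~\ref{sec:alg} describes \algo{} and states its guarantee, and Section~\ref{sec:app} derives the consequences for SDPs in standard form. The proofs are in the appendices.

\section{Preliminaries}\label{sec:prelim}

We write $\ip{P}{Q}=\tr(PQ)$ for symmetric matrices, $\|\cdot\|$ for the Euclidean and operator norms, and $\|u\|_P=(u^\top Pu)^{1/2}$. Throughout, $m,n\ge1$, and the data are scaled so that $\|C\|\le1$ and $\|A_j\|\le1$ for all $j$. Dividing each matrix by its Frobenius norm achieves this. We put
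\[
d=m+1\qquad\text{and}\qquad k=\lceil n/d\rceil .
\]

\paragraph{The eigenvalue problem.}
For $y\in[-1,1]^m$ and $Z\succeq0$ with $\tr Z=1$, let
\[
f(y)=\lambda_{\max}\Big(C-\sum_{j=1}^m y_jA_j\Big),\qquad \val(Z)=\ip{C}{Z}-\sum_{j=1}^m|\ip{A_j}{Z}| .
\]
Then $\val(Z)\le\ip{Z}{C-\sum_jy_jA_j}\le f(y)$, and our task is to find a pair for which the gap is at most $\eps$. For $x=(y,z)\in\R^m\times\R$ and symmetric $W$, define
\[
S(x)=zI+\sum_{j=1}^m y_jA_j-C,\qquad \cA(W)=\big(\ip{A_1}{W},\dots,\ip{A_m}{W},\tr W\big)\in\R^d .
\]
Thus $S(x)\succeq0$ if and only if $f(y)\le z$, and $\ip{W}{S(x)}=\cA(W)^\top x-\ip{C}{W}$.

\paragraph{Cuts and states.}
The algorithm works with linear consequences of the constraints.

\begin{definition}[Cut]
A \emph{cut} is an affine function $s(x)=a^\top x-b$ on $\R^d$ of one of the following types:
\begin{itemize}
\item a \emph{box cut} $c\,(1\pm y_j)$ with $c\ge0$ (this includes the zero function);
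\item an \emph{objective cut} $c\,(\zeta-z)$ with $c>0$, whose \emph{level} is $\zeta$;
\item a \emph{spectral cut} $\ip{W}{S(x)}$, where $W$ is a sum of at most $k$ positive semidefinite matrices of rank one, stored in factored form.
\end{itemize}
\end{definition}

We use the following absolute constants, and $N$ is the number of cuts kept:
\begin{equation}\label{eq:const}
\delta=2^{-10},\qquad\beta=2^{14},\qquad\gamma=2^{-24},\qquad\sigma=2^{-36},\qquad N=4d/\sigma .
\end{equation}

\begin{definition}[State]\label{def:state}
A \emph{state} consists of cuts $s_i(x)=a_i^\top x-b_i$, \emph{weights} $w_i$ and \emph{offsets} $r_i$ for $i\in[N]$, a symmetric matrix $X$, and an \emph{incumbent} $(\bar y,\bar z)\in[-1,1]^m\times\R$. It is \emph{valid} if:
\begin{itemize}
\item the $a_i$ span $\R^d$, $X\succ0$, and $w_i\ge\sigma$ and $|r_i|\le2\delta$ for all $i$;
\item every objective cut has level at least $\bar z$;
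\item it is \emph{balanced}, meaning that $\sum_i(1+r_i)a_i+\frac1k\cA(X)=0$.
\end{itemize}
It is \emph{sound} if $f(\bar y)\le\bar z$.
\end{definition}

From here until Section~\ref{sec:app}, the symbols $b_i$ and $X$ refer to the state and not to \eqref{eq:sdp}. Balance says that the Lagrangian
\[
\cL(x)=\sum_{i=1}^N(1+r_i)\,s_i(x)+\frac1k\ip{X}{S(x)}
\]
does not depend on $x$. We denote its value by $\Gamma$. We also let
\begin{equation}\label{eq:Z}
Z_0=\frac1kX+\sum_{i\ \text{spectral}}(1+r_i)W_i,\qquad t=\sum_{i\ \text{objective}}(1+r_i)\|a_i\|,
\end{equation}
where $W_i$ is the matrix of the spectral cut $s_i$. Lemma~\ref{lem:cert} shows that $\tr Z_0=t$ and that $\Gamma/t$ bounds the gap between $\bar z$ and $\val(Z_0/t)$. Lastly, with $h(\tau)=\sqrt{\tau^2+\sigma^2}$, we associate with a state the quantities
\[
H=\sum_{i=1}^N\frac{a_ia_i^\top}{w_i},\qquad\tau_i=\|a_i\|_{H^{-1}},\qquad h_i=h(\tau_i).
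\]

\paragraph{Computational model.}
We count arithmetic operations, comparisons and square roots on real numbers, and draws from the uniform distribution on $[-1,1]$. Evaluating $S(x)$ or $\cA(W)$ costs $O(\nnz+n^2)$. The only algorithmic fact we import is the following: given a Cholesky factor of an $n\times n$ matrix $P\succ0$ and a vector $u$ with $P\pm uu^\top\succ0$, a Cholesky factor of $P\pm uu^\top$ can be computed in $O(n^2)$ operations \cite{GGMS74}.

\paragraph{Additional notation.}
Logarithms are natural unless a base is shown. The notation $\wO$ hides factors polylogarithmic in $m$, $n$, $1/\eps$ and the inverse failure probability. For a symmetric matrix $S$ and $X\succ0$, we let $\phi_S(X)=\log\det X-\ip{X}{S}$. This function is concave, and when $S\succ0$ it is maximized at $X=S^{-1}$.

\section{Algorithm and Running Time Guarantees}\label{sec:alg}

\algo{} (Algorithm~\ref{alg:main}) moves from one valid state to another until $\Gamma\le\eps t$. Its analysis rests on a potential $\Psi$ with two properties:
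\begin{itemize}
\item every iteration raises $\Psi$ by an absolute constant;
\item as long as $\Gamma>\eps t$, the potential exceeds its initial value by at most $O(d\log(d/\eps))$.
\end{itemize}
Each iteration costs $\wO(\nnz+m^2+kn^2)$, and this gives \eqref{eq:ours}.

\subsection{Newton Iterations with Scalar and Matrix Landmarks}

\paragraph{Scalar landmarks.}
The multiplier of the $i$th cut is $\lambda_i=1+r_i$. We store each cut scaled so that its landmark is at $\lambda_i=1$. Up to a constant, the second-order expansion of the barrier term $\beta w_i(\lambda_i-\log\lambda_i)$ at this landmark is $\frac\beta2w_ir_i^2$. A Newton step with the Hessian frozen at the landmarks therefore minimizes
\[
E=\Gamma+\frac\beta2\sum_{i=1}^Nw_ir_i^2
\]
over balanced offsets. The minimizer $r^\star$ and its Lagrange multiplier $x$, which is our query point, are
\begin{equation}\label{eq:newton}
x=H^{-1}\Big(\sum_{i=1}^N\Big(\beta+\frac{b_i}{w_i}\Big)a_i+\frac\beta k\cA(X)\Big),\qquad r_i^\star=-\frac{s_i(x)}{\beta w_i}.
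\end{equation}
If some offset reaches $\pm\delta$ on the way to $r^\star$, we stop there and refresh that one landmark. Weights are refreshed in the same lazy manner, when $w_i$ drifts away from $h_i$. Both operations are rank-one changes of $H$.

\paragraph{The matrix landmark.}
The matrix $X$ is a landmark for $S(x)^{-1}$, so that $X\otimes X$ is an outdated Hessian of $-\log\det S$. We never pull this Hessian back to $\R^d$. Instead, $X$ serves both as a preconditioner and as a part of the dual solution. The routine \probe{} (Algorithm~\ref{alg:probe}) applies the power method with a random start \cite{KW92} to the preconditioned slack matrix. It either declares $S=S(x)$ positive definite, or finds matrices $U,V\succeq0$ of rank at most $k$ such that $X+U-V$ has a larger value of $\phi_S$ than $X$ by $\Omega(k)$, while $\ip US$ and $\ip VS$ are at most $k/2$. When $m\ge n$ we have $k=1$, and this is a single rank-one correction.

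Changing $X$ destroys the balance, and the cost of restoring it is governed by $\|\cA(U)\|_{H^{-1}}$ and $\|\cA(V)\|_{H^{-1}}$. If both are $O(k)$, a short step towards $X+U-V$ gains more than it costs. If one of them is large, the corresponding spectral cut has a small value at $x$ relative to the length of its normal, and we insert it.

Two short procedures complete the description.
\begin{itemize}
\item \reb{} computes $v=\sum_i(1+r_i)a_i+\frac1k\cA(X)$ and sets $r_i\gets r_i-a_i^\top H^{-1}v/w_i$ for all $i$. Here $H$ is formed from the current cuts and weights.
\item $\ins(s)$ scales the cut $s=a^\top(\cdot)-b$ by a positive factor so that $\|a\|_{H^{-1}}=\gamma$, picks an index $\ell$ with $\tau_\ell\le\sigma$, sets $(s_\ell,w_\ell,r_\ell)\gets(s,\gamma,0)$, and calls \reb.
\end{itemize}

\begin{algorithm}[t]
\caption{\algo: Landmark Method for Positive Semidefinite Programs}\label{alg:main}
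\begin{algorithmic}[1]
\REQUIRE Matrices $C,A_1,\dots,A_m$, an accuracy $\eps$, and an integer $q\ge1$.
\STATE Let $c_j=\tr(A_j)/n$. Take the cuts $(1-\frac{c_j}2)(1+y_j)$ and $(1+\frac{c_j}2)(1-y_j)$ for $j\in[m]$, and $1-z$, each with weight $1$. Let the remaining cuts be zero, with weight $\sigma$.
\STATE Set $r=0$, $X=\frac knI$, and $(\bar y,\bar z)=(0,1)$.
\WHILE{$\Gamma>\eps t$}
\IF{$|h_i-w_i|>w_i/2$ for some $i$}
\STATE Set $w_i\gets h_i$ for one such $i$. \cmt{reweighting step}
\ELSE
\IF{$\|r\|_\infty<\delta$}
\STATE Compute $x=(y,z)$ and $r^\star$ from \eqref{eq:newton}.
\STATE Move $r$ along the segment $[r,r^\star]$ as far as $\|r\|_\infty\le\delta$ allows. \cmt{Newton move}
\ENDIF
\IF{$|r_i|\ge\delta$ for some $i$}
\STATE For one such $i$, set $s_i\gets(1+r_i)s_i$ and then $r_i\gets0$. \cmt{landmark step}
\ELSIF{$y\notin[-1,1]^m$}
\STATE \ins{} a box cut that is negative at $x$. \cmt{insertion step}
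\ELSIF{$\probe(S(x),X)$ returns \defin}
\STATE If $z<\bar z$, set $(\bar y,\bar z)\gets(y,z)$.
\STATE \ins{} the objective cut of level $\bar z$. \cmt{insertion step}
\ELSIF{the returned pair $(U,V)$ has a member $W$ with $\|\cA(W)\|_{H^{-1}}\ge16k$}
\STATE \ins{} the spectral cut $\ip{W}{S(\cdot)}$. \cmt{insertion step}
\ELSE
\STATE Set $X\gets X+\frac\gamma{16}(U-V)$ and call \reb. \cmt{matrix step}
\ENDIF
\ENDIF
\ENDWHILE
\RETURN $\bar y$ and $Z=Z_0/t$, with $Z_0$ and $t$ as in \eqref{eq:Z}.
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[t]
\caption{$\probe(S,X)$}\label{alg:probe}
\begin{algorithmic}[1]
\STATE Set $U=V=0$.
\FOR{$k$ rounds}
\STATE Let $K$ be a Cholesky factor of $X+U-V$, and let $D=K^\top SK-I$. \cmt{D is never formed}
\STATE Draw $\xi_0$ uniformly from $[-1,1]^n$, and compute $\xi_{j+1}=D\xi_j$ for $j=0,\dots,q-1$.
\STATE If $\|\xi_{j+1}\|\le\frac12\|\xi_j\|$ for all $j<q$, return \defin.
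\STATE Otherwise, use Lemma~\ref{lem:two} to obtain a unit vector $e$ with $|e^\top De|\ge\frac12$.
\STATE Set $u=Ke$ and $\rho=u^\top Su$.
\STATE If $\rho\le\frac12$, set $U\gets U+uu^\top$. Otherwise, set $V\gets V+uu^\top/(2\rho)$.
\ENDFOR
\RETURN $(U,V)$.
\end{algorithmic}
\end{algorithm}

\subsection{Generic Guarantee of \algo}

The following is our main result. Its proof is in Appendix~\ref{app:main}.

\begin{theorem}[Main theorem]\label{thm:main}
Let $\eps,p\in(0,1)$, and put
\[
L=\log(2d/\eps),\qquad T=\lceil2^{50}dL\rceil,\qquad q=\lceil\log_2(nkT/p)\rceil=O\big(\log(2mnL/p)\big).
\]
With probability at least $1-p$, Algorithm~\ref{alg:main} stops after at most $T$ iterations and returns $\bar y\in[-1,1]^m$ and $Z\succeq0$ with $\tr Z=1$ such that
\[
f(\bar y)-\val(Z)\le\eps .
\]
In that event, the number of operations is
\begin{equation}\label{eq:cost}
O\Big(L\cdot\big(m\cdot\nnz+m^3+q\,(m+n)\,n^2\big)\Big),
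\end{equation}
and the algorithm stores $O(m^2+n^2)$ numbers in addition to the input.
\end{theorem}

Since $mn^2\le m^3+n^3$, the bound \eqref{eq:cost} implies \eqref{eq:ours}.

\begin{remark}
The output can be verified in $O(\nnz+n^3)$ operations, by attempting a Cholesky factorization of $S(\bar y,\val(Z)+2\eps)$. The attempt succeeds if the gap is at most $\eps$, and success proves that the gap is below $2\eps$. Restarting after a failed check, or after $T$ iterations, gives an algorithm that is always correct and has the same expected cost when $p=1/2$.
\end{remark}

\section{Application to Semidefinite Programs in Standard Form}\label{sec:app}

An exact penalty term turns \eqref{eq:sdp} into the eigenvalue problem of Section~\ref{sec:prelim}. The resulting guarantee is of the same type as that of \cite{JKLPS20}, and it needs no strict feasibility. The corollaries in this section are proved in Appendix~\ref{app:cor}.

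\begin{corollary}[Standard form]\label{cor:sdp}
Suppose that \eqref{eq:sdp} has an optimal solution of trace at most a given $R>0$, and let $\eps,p\in(0,1)$. With probability at least $1-p$, and within the bound \eqref{eq:cost}, one can compute $X\succeq0$ with $\tr X\le R$ such that
\[
\ip CX\ge\OPT-\eps R\qquad\text{and}\qquad\sum_{j=1}^m|\ip{A_j}{X}-b_j|\le\eps R .
\]
\end{corollary}

\subsection{Implications for Sparse Constraints}

\paragraph{General sparse programs.}
If $2<\omega\le5/2$, then \eqref{eq:ours} is polynomially smaller than all of \eqref{eq:cp}--\eqref{eq:tall} whenever, with polynomial margins,
\[
n^{3-\omega}\ll m\ll n^{\omega/2}\qquad\text{and}\qquad\nnz\ll n^\omega .
\]
This range contains $m=\Theta(n)$ and $\nnz=O(n^2)$, where the saving is a factor $n^{\omega-2}$. If the eigenvalue computations behind \eqref{eq:cp} use classical arithmetic, then \eqref{eq:ours} is never worse than \eqref{eq:cp}, and in the same regime the saving is a factor $n$.

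\paragraph{The Max-Cut relaxation.}
For the relaxation of Goemans and Williamson \cite{GW95}, the output can be made exactly feasible.

\begin{corollary}[Unit diagonal]\label{cor:maxcut}
Consider maximizing $\ip CX$ over $X\succeq0$ with $X_{jj}=1$ for all $j$. A feasible $X$ with $\ip CX\ge\OPT-\eps$ can be computed, with probability at least $1-p$, in $O\big(n^3\log(2n/\eps)\cdot\log(2n\log(2n/\eps)/p)\big)$ operations.
\end{corollary}

Interior-point methods solve this problem in $\wO(\sqrt n)$ iterations of $O(n^3)$ classical operations each \cite{HRVW96}, so Corollary~\ref{cor:maxcut} saves a factor $\sqrt n$ in classical arithmetic. With fast matrix multiplication those methods take $\wO(n^{\omega+1/2})$ operations on this particular problem, which is asymptotically less than our bound.

\subsection{Implications for Factored Constraints}

In phase retrieval, and in sum-of-squares programs written in an interpolation basis, the constraint matrices are dense but have low rank. Since \algo{} can be run with matrix-vector products alone, it benefits from this structure too.

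\begin{corollary}[Factored constraints]\label{cor:factored}
Suppose that each $A_j$ is given as a signed sum of matrices $vv^\top$, and that all these vectors $v$ together have $J$ non-zero entries. Then Theorem~\ref{thm:main} and Corollary~\ref{cor:sdp} hold with \eqref{eq:cost} replaced by $O\big(L\,(q(m+n)(J+n^2+m)+m^3)\big)$. For rank-one constraints this is $\wO(m^3+n^3)$.
\end{corollary}

\begin{thebibliography}{HJSTZ22}\small
\bibitem[AB92]{AB92} K.~M. Anstreicher and R.~A. Bosch. Long steps in an $O(n^3L)$ algorithm for linear programming. \emph{Mathematical Programming}, 54, 1992.
\bibitem[ADV+25]{ADV25} J.~Alman, R.~Duan, V.~Vassilevska Williams, Y.~Xu, Z.~Xu, and R.~Zhou. More asymmetry yields faster matrix multiplication. In \emph{SODA}, 2025.
\bibitem[AK07]{AK07} S.~Arora and S.~Kale. A combinatorial, primal-dual approach to semidefinite programs. In \emph{STOC}, 2007.
\bibitem[Ali95]{Ali95} F.~Alizadeh. Interior point methods in semidefinite programming with applications to combinatorial optimization. \emph{SIAM Journal on Optimization}, 5(1), 1995.
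\bibitem[CGG+26]{CGG26} Y.~Cai, A.~Gupta, V.~Gupta, G.~Guruganesh, Y.~Jiang, C.~Liaw, A.~Mehta, R.~Paes Leme, G.~Velegkas, and D.~Wang. Efficient online inverse optimization with $O(d)$ regret. arXiv:2609.13440, 2026.
\bibitem[CP15]{CP15} M.~B. Cohen and R.~Peng. $\ell_p$ row sampling by Lewis weights. In \emph{STOC}, 2015.
\bibitem[DH07]{DH07} J.~Dunagan and N.~J.~A. Harvey. Iteratively constructing preconditioners via the conjugate gradient method. In \emph{STOC}, 2007.
\bibitem[GGMS74]{GGMS74} P.~E. Gill, G.~H. Golub, W.~Murray, and M.~A. Saunders. Methods for modifying matrix factorizations. \emph{Mathematics of Computation}, 28, 1974.
\bibitem[GM23]{GM23} K.~Gatmiry and Z.~Mhammedi. Projection-free online convex optimization via efficient Newton iterations. arXiv preprint, June 2023.
\bibitem[Gon89]{Gon89} C.~C. Gonzaga. An algorithm for solving linear programming problems in $O(n^3L)$ operations. In \emph{Progress in Mathematical Programming}. Springer, 1989.
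\bibitem[GW95]{GW95} M.~X. Goemans and D.~P. Williamson. Improved approximation algorithms for maximum cut and satisfiability problems using semidefinite programming. \emph{Journal of the ACM}, 42(6), 1995.
\bibitem[HJS+22]{HJSTZ22} B.~Huang, S.~Jiang, Z.~Song, R.~Tao, and R.~Zhang. Solving SDP faster: A robust IPM framework and efficient implementation. In \emph{FOCS}, 2022.
\bibitem[HR00]{HR00} C.~Helmberg and F.~Rendl. A spectral bundle method for semidefinite programming. \emph{SIAM Journal on Optimization}, 10(3), 2000.
\bibitem[HRVW96]{HRVW96} C.~Helmberg, F.~Rendl, R.~J. Vanderbei, and H.~Wolkowicz. An interior-point method for semidefinite programming. \emph{SIAM Journal on Optimization}, 6(2), 1996.
\bibitem[JKL+20]{JKLPS20} H.~Jiang, T.~Kathuria, Y.~T. Lee, S.~Padmanabhan, and Z.~Song. A faster interior point method for semidefinite programming. In \emph{FOCS}, 2020.
\bibitem[JLSW20]{JLSW20} H.~Jiang, Y.~T. Lee, Z.~Song, and S.~C.-W. Wong. An improved cutting plane method for convex optimization, convex-concave games, and its applications. In \emph{STOC}, 2020.
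\bibitem[Kar84]{Kar84} N.~Karmarkar. A new polynomial-time algorithm for linear programming. \emph{Combinatorica}, 4, 1984.
\bibitem[KM03]{KM03} K.~Krishnan and J.~E. Mitchell. Properties of a cutting plane method for semidefinite programming. Technical report, 2003.
\bibitem[KW92]{KW92} J.~Kuczy\'nski and H.~Wo\'zniakowski. Estimating the largest eigenvalue by the power and Lanczos algorithms with a random start. \emph{SIAM Journal on Matrix Analysis and Applications}, 13(4), 1992.
\bibitem[LH74]{LH74} C.~L. Lawson and R.~J. Hanson. \emph{Solving Least Squares Problems}. Prentice-Hall, 1974.
\bibitem[LSW15]{LSW15} Y.~T. Lee, A.~Sidford, and S.~C.-W. Wong. A faster cutting plane method and its implications for combinatorial and convex optimization. In \emph{FOCS}, 2015.
\bibitem[NN94]{NN94} Y.~Nesterov and A.~Nemirovskii. \emph{Interior-Point Polynomial Algorithms in Convex Programming}. SIAM, 1994.
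\bibitem[Ope26]{OAI26} OpenAI. An upper bound of $9/4$ for the matrix multiplication exponent. Preprint, October 2026.
\bibitem[SZ26]{SZ26} Z.~Song and R.~Zhang. A matrix Lee--Sidford barrier and faster semidefinite programming. arXiv:2611.30757, 2026.
\bibitem[TKE88]{TKE88} S.~P. Tarasov, L.~G. Khachiyan, and I.~I. Erlikh. The method of inscribed ellipsoids. \emph{Soviet Mathematics Doklady}, 37, 1988.
\bibitem[Vai90]{Vai90} P.~M. Vaidya. An algorithm for linear programming which requires $O(((m+n)n^2+(m+n)^{1.5}n)L)$ arithmetic operations. \emph{Mathematical Programming}, 47, 1990.
\bibitem[Vai96]{Vai96} P.~M. Vaidya. A new algorithm for minimizing convex functions over convex sets. \emph{Mathematical Programming}, 73, 1996.
\bibitem[Vla23]{Vla23} A.~Vladu. Interior point methods with a gradient oracle. In \emph{STOC}, 2023.
\end{thebibliography}

\appendix

\section{Properties of the Potential}\label{app:pot}

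For vectors $a_1,\dots,a_N$ that span $\R^d$ and a matrix $B\succ0$, define
\[
F(B)=\frac12\log\det B+\sum_{i=1}^Nh(\|a_i\|_{B^{-1}}),\qquad\cM(B)=\sum_{i=1}^N\frac{a_ia_i^\top}{h(\|a_i\|_{B^{-1}})},\qquad G=\inf_{B\succ0}F(B).
\]
Given weights as well, define
\[
g=\frac12\log\det H+\frac d2+\frac12\sum_{i=1}^N\Big(w_i+\frac{\sigma^2}{w_i}\Big).
\]
The potential of a valid state is
\begin{equation}\label{eq:psi}
\Psi=G-\frac14(g-G)+\frac1k\log\det X-E .
\end{equation}
It appears only in the analysis. Informally, $G$ and $\log\det X$ measure how tightly the cuts and the matrix landmark localize the solution, and $g-G$ measures how outdated the weights are.

We use three elementary properties of $h$: it is $1$-Lipschitz, it satisfies $\max\{\tau,\sigma\}\le h(\tau)\le\tau+\sigma$, and $h(c\tau)/h(\tau)$ lies between $1$ and $c$ for every $c>0$. Part (iii) of the next lemma is the contraction argument of \cite{CP15}.

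\begin{lemma}\label{lem:lewis}
\textup{(i)} $G\le g$. \textup{(ii)} The infimum defining $G$ is attained, and every minimizer $B$ satisfies $B=\cM(B)$. \textup{(iii)} If $P\succ0$ satisfies $\frac13P\preceq\cM(P)\preceq3P$, then every minimizer $B$ satisfies
\[
\tfrac13\|u\|_{P^{-1}}\le\|u\|_{B^{-1}}\le3\|u\|_{P^{-1}}\qquad\text{for all }u\in\R^d .
\]
\end{lemma}

\begin{proof}
(i) We have $h_i\le\frac12(w_i+h_i^2/w_i)$ and $\sum_i\tau_i^2/w_i=\tr(H^{-1}H)=d$. Hence $G\le F(H)\le g$.

(ii) Let $Y=B^{-1}$ have eigenvalues $\mu_1,\dots,\mu_d$. Because the $a_i$ span $\R^d$, there is $c>0$ such that $\sum_ih(\|a_i\|_Y)\ge(\sum_ia_i^\top Ya_i)^{1/2}\ge c\sum_j\sqrt{\mu_j}$. Therefore $F\ge\sum_j(c\sqrt{\mu_j}-\frac12\log\mu_j)$. Each summand is bounded below and tends to infinity as $\mu_j\to0$ or $\mu_j\to\infty$, so the infimum is attained. The gradient of $F$ with respect to $Y$ is $\frac12(\cM(B)-B)$, and it vanishes at a minimizer.

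(iii) Let $c\ge1$ be the least number with $P/c\preceq B\preceq cP$. Then $h(\|a_i\|_{B^{-1}})$ is within a factor $\sqrt c$ of $h(\|a_i\|_{P^{-1}})$ for all $i$. Hence $c^{-1/2}\cM(P)\preceq\cM(B)\preceq c^{1/2}\cM(P)$. Since $\cM(B)=B$, this gives $P/(3\sqrt c)\preceq B\preceq3\sqrt c\,P$. By minimality $c\le3\sqrt c$, that is, $c\le9$.
\end{proof}

\section{Technical Lemmas}\label{app:tech}

The four lemmas of this section are proved in Appendix~\ref{app:proofs}. The first describes \probe. We say that a call \emph{errs} if it returns \defin{} although $S$ is not positive definite.

\begin{lemma}[Probing the slack matrix]\label{lem:probe}
Let $S$ be symmetric and $X\succ0$. Then $\probe(S,X)$ errs with probability at most $kn2^{-q}$. If it returns $(U,V)$, then $U,V\succeq0$, $X+U-V\succ0$, and
\[
\ip US\le\frac k2,\qquad\ip VS\le\frac k2,\qquad\phi_S(X+U-V)\ge\phi_S(X)+\frac k{12}.
\]
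Given $S$ and a Cholesky factor of $X$, the call costs $O(kqn^2)$.
\end{lemma}

The next lemma justifies the stopping rule.

\begin{lemma}[Certificate]\label{lem:cert}
In a valid state, $Z_0\succ0$, $\tr Z_0=t$, and $\bar z-\val(Z_0/t)\le\Gamma/t$. If the state is also sound, then $\sum_i\|a_i\|\le2\Gamma+6dt$.
\end{lemma}

The last two lemmas are the properties of $\Psi$ announced in Section~\ref{sec:alg}.

\begin{lemma}[Progress]\label{lem:progress}
An iteration of Algorithm~\ref{alg:main} that starts from a valid state is well defined, ends in a valid state, and raises $\Psi$ by at least $2^{-46}$.
\end{lemma}

\begin{lemma}[Range]\label{lem:range}
The initial state is valid and sound, and has $\Psi\ge-4d-d\log d$. Every valid and sound state with $\Gamma>\eps t$ has $\Psi\le2d\log(16d^2/\eps)+5d$.
\end{lemma}

\section{Proofs of the Main Results}

\subsection{Proof of Theorem~\ref{thm:main}}\label{app:main}

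\begin{proof}
We bound the number of iterations, check the output, and then count operations.

\textbf{Bounding the number of iterations.}
By Lemmas~\ref{lem:progress} and~\ref{lem:range}, all states are valid. Each call to \probe{} uses fresh randomness, so by Lemma~\ref{lem:probe} the probability that some call in the first $T$ iterations errs is at most $Tkn2^{-q}\le p$. Assume that none does. The incumbent is only ever replaced by a point $x$ with $y\in[-1,1]^m$ and $S(x)\succ0$, so the states reached in these iterations are sound.

If the loop condition still holds after $j\le T$ iterations, Lemmas~\ref{lem:progress} and~\ref{lem:range} give
\[
2^{-46}j\le2d\log(16d^2/\eps)+9d+d\log d\le15dL .
\]
The last inequality uses $L\ge\log4$. Thus $j<T$, and the loop ends after at most $T$ iterations.

\textbf{Correctness.}
At termination $\Gamma\le\eps t$. By soundness and Lemma~\ref{lem:cert}, $Z$ is positive semidefinite with unit trace, and $f(\bar y)-\val(Z)\le\bar z-\val(Z)\le\eps$.

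\textbf{Bounding the cost.}
We maintain $H^{-1}$, the numbers $\tau_i^2$, the matrix $X$, a Cholesky factor of $X$, and the vector $\cA(X)$. The initial $H$ and $X$ are diagonal. An iteration changes $H$ by at most two terms of the form $c\,aa^\top$; in an insertion we add the new term before removing the old one. For such a change, put $u=H^{-1}a$ and $c'=c/(1+c\,a^\top u)$. By the Sherman--Morrison formula, $H^{-1}$ decreases by $c'uu^\top$ and each $\tau_i^2$ decreases by $c'(a_i^\top u)^2$. For the one cut that changed, we recompute $\tau_i$ directly. All of this costs $O(Nd)=O(m^2)$, and so do the Newton move and \reb. The stopping test costs $O(N+n^2)$, since $\Gamma=-\sum_i(1+r_i)b_i-\ip CX/k$.

Forming $S(x)$, running \probe, and computing $\cA(W)$ and $\ip CW$ for $W\in\{U,V\}$ costs $O(\nnz+kqn^2)$. A matrix step applies $k$ rank-one changes to $X$. If we apply those of $U$ first, all intermediate matrices are positive definite, so the Cholesky factor is updated in $O(kn^2)$ operations. An iteration therefore costs $O(\nnz+m^2+kqn^2)$.

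Since $T=O(dL)$ and $dk\le n+d$, the loop obeys \eqref{eq:cost}. Assembling $Z$ at the end takes $O(Nkn^2)=O((m+n)n^2)$ operations. The cuts occupy $O(N(d+kn))=O(m^2+n^2)$ numbers, and so does everything else.
\end{proof}

\subsection{Proofs of the Corollaries}\label{app:cor}

\begin{proof}[Proof of Corollary~\ref{cor:sdp}]
Let $X^\star$ be an optimal solution with $\tr X^\star\le R$. Then $|b_j|\le R$ and $|\OPT|\le R$. Apply Theorem~\ref{thm:main} with accuracy $\eps^2/6$ to the $(n+1)\times(n+1)$ matrices
\[
\widetilde C=\frac\eps6\,(C\oplus0),\qquad\widetilde A_j=\frac12\Big((A_j\oplus0)-\frac{b_j}RI\Big),
\]
which have norm at most $1$. The number of non-zeros grows by at most $m(n+1)$, and this is absorbed in \eqref{eq:cost}.

For $Z\succeq0$ of unit trace, let $X$ be $R$ times its leading $n\times n$ block, and let $\Delta=\sum_j|\ip{A_j}X-b_j|$. Then $R\cdot\val(Z)=\frac\eps6\ip CX-\frac12\Delta$. The matrix $Z^\star=(X^\star/R)\oplus(1-\tr X^\star/R)$ has $R\cdot\val(Z^\star)=\frac\eps6\OPT$. The output $Z$ satisfies $\val(Z)\ge f(\bar y)-\eps^2/6\ge\val(Z^\star)-\eps^2/6$, and hence
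\[
\frac\eps6\big(\ip CX-\OPT\big)-\frac12\Delta\ge-\frac{\eps^2R}6 .
\]
Using $\Delta\ge0$ gives $\ip CX\ge\OPT-\eps R$. Using $\ip CX-\OPT\le2R$ gives $\Delta\le\frac23\eps R+\frac13\eps^2R\le\eps R$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:maxcut}]
Here $m=\nnz=R=n$. Let $\eta=\eps/(4n)$ and apply Corollary~\ref{cor:sdp} with accuracy $\eta/n$. We obtain $X\succeq0$ with $\tr X\le n$, $\sum_j|X_{jj}-1|\le\eta$, and $\ip CX\ge\OPT-\eta$. Let $X'=X/(1+\eta)+D$, where $D$ is the diagonal matrix that makes the diagonal of $X'$ equal to one. Then $D\succeq0$, so $X'$ is feasible, and $\tr D\le n-(n-\eta)/(1+\eta)\le(n+1)\eta$. Therefore $|\ip C{X'-X}|\le\eta\tr X+\tr D\le(2n+1)\eta$, and the total loss is at most $(2n+2)\eta\le\eps$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:factored}]
We do not form $S(x)$. A product $S(x)u$, and the values $\cA(uu^\top)$ and $u^\top Cu$, each cost $O(J+n^2+m)$. This remains true after the shifts by multiples of $I$ in the proof of Corollary~\ref{cor:sdp}. An iteration needs $O(kq)$ such evaluations, and the initial traces cost $O(J+m)$. The rest of the count in Appendix~\ref{app:main} is unchanged. For rank-one constraints, $J\le mn$.
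\end{proof}

\section{Proofs of the Technical Lemmas}\label{app:proofs}

\subsection{Proof of Lemma~\ref{lem:probe}}

\begin{proof}
Consider one round, and suppose inductively that $X'=X+U-V=KK^\top$ is positive definite at its start.

\textbf{The error probability.}
If $S$ is not positive definite, then $D$ has a unit eigenvector $e_0$ with eigenvalue at most $-1$, and $e_0$ can be chosen before $\xi_0$ is drawn. If the round returns \defin, then
\[
|e_0^\top\xi_0|\le|e_0^\top\xi_q|\le2^{-q}\|\xi_0\|\le2^{-q}\sqrt n .
\]
Some coordinate of $e_0$ has absolute value at least $1/\sqrt n$. Conditionally on the other coordinates of $\xi_0$, the displayed event confines the corresponding coordinate of $\xi_0$ to an interval of length at most $2n2^{-q}$. Its probability is therefore at most $n2^{-q}$. A union bound over the $k$ rounds gives the first claim.

\textbf{The gain.}
If the round does not return, then $\|D\xi_j\|>\frac12\|\xi_j\|$ for some $j$, and Lemma~\ref{lem:two} provides $e$. We have $u^\top X'^{-1}u=1$ and $\rho=1+e^\top De$, so $\rho\le\frac12$ or $\rho\ge\frac32$.

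If $\rho\le\frac12$, adding $uu^\top$ doubles $\det X'$. Then $\phi_S(X')$ grows by $\log2-\rho\ge\frac1{12}$, and $\ip US$ grows by $\rho\le\frac12$.

If $\rho\ge\frac32$, subtracting $uu^\top/(2\rho)$ keeps $X'$ positive definite and multiplies its determinant by $1-\frac1{2\rho}\ge\frac23$. Then $\phi_S(X')$ grows by at least $\log\frac23+\frac12\ge\frac1{12}$, and $\ip VS$ grows by $\frac12$.

Summing over the rounds gives the three inequalities. Each round makes $O(q)$ products with $K$, $K^\top$ and $S$, and one update of a working copy of the Cholesky factor, so the call costs $O(kqn^2)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:cert}}

\begin{proof}
Grouping the cuts by type, we can write
\[
\cL(x)=\ip{Z_0}{S(x)}+\sum_{j=1}^m\big(\pi_j^+(1+y_j)+\pi_j^-(1-y_j)\big)+\sum_{i\ \text{objective}}t_i(\zeta_i-z),
\]
where $\pi_j^\pm\ge0$, $t_i\ge0$, $\sum_it_i=t$, and $\zeta_i\ge\bar z$. Also $Z_0\succeq X/k\succ0$. Since $\cL$ is constant, the coefficients of $z$ and $y_j$ vanish. This gives $\tr Z_0=t$ and $\ip{A_j}{Z_0}=\pi_j^--\pi_j^+$. With $\Pi=\sum_j(\pi_j^++\pi_j^-)$, evaluating at $x=0$ yields
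\begin{equation}\label{eq:gamma}
\Gamma\ge-\ip C{Z_0}+\Pi+t\bar z .
\end{equation}
As $\Pi\ge\sum_j|\ip{A_j}{Z_0}|$, we conclude that $\Gamma\ge t\,(\bar z-\val(Z_0/t))$.

If the state is sound, then $\bar z\ge f(\bar y)\ge-d$. Together with $\ip C{Z_0}\le t$, \eqref{eq:gamma} gives $\Pi\le\Gamma+(d+1)t$. For $W\succeq0$ we have $\|\cA(W)\|\le\sqrt d\,\tr W$. Hence
\[
\sum_i(1+r_i)\|a_i\|\le\Pi+t+\sqrt d\,t\le\Gamma+3dt,
\]
where we used $d\ge2$. The claim follows because $1+r_i\ge\frac12$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:progress}}

\begin{proof}
A superscript $+$ marks quantities after the step under discussion. Recall that $\Psi=\frac54G-\frac14g+\frac1k\log\det X-E$. By \eqref{eq:const},
\[
\beta\delta=16,\qquad2\beta\delta^2=\tfrac1{32},\qquad2\beta\gamma=\tfrac1{512},\qquad\sigma=2^{-12}\gamma,\qquad4\gamma\le\delta .
\]
In a balanced state $\Gamma=\cL(x)$ for every $x$, so
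\begin{equation}\label{eq:E}
E=\sum_{i=1}^N\Big[(1+r_i)s_i(x)+\frac\beta2w_ir_i^2\Big]+\frac1k\ip X{S(x)}\qquad\text{for every }x\in\R^d .
\end{equation}

\textbf{Reweighting step.}
The new weight is $h_i\ge\sigma$, so the state stays valid, and $G$, $X$ and $\Gamma$ do not change. By the matrix determinant lemma and $\log(1+s)\le s$, the quantity $\log\det H$ grows by at most $(1/h_i-1/w_i)\tau_i^2$. Since $\tau_i^2+\sigma^2=h_i^2$,
\[
g^+-g\le h_i-\frac12\Big(w_i+\frac{h_i^2}{w_i}\Big)=-\frac{(h_i-w_i)^2}{2w_i}\le-\frac{|h_i-w_i|}4 .
\]
Also $E^+-E\le\frac\beta2(2\delta)^2|h_i-w_i|=\frac1{32}|h_i-w_i|$. Therefore
\[
\Psi^+-\Psi\ge\Big(\frac1{16}-\frac1{32}\Big)|h_i-w_i|\ge\frac\sigma{64}.
\]

In all remaining cases $|h_i-w_i|\le w_i/2$ for every $i$, and so
\begin{equation}\label{eq:settled}
\tau_i\le h_i\le\tfrac32w_i,\qquad w_i\le2h_i,\qquad\tfrac23H\preceq\cM(H)\preceq2H .
\end{equation}
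We will use the following comparison twice. Suppose that only the $i$th normal changes, from $a_i$ to $a_i^+$, and let $B$ minimize $F^+$. Since $G^+=F^+(B)$ and $G\le F(B)$,
\begin{equation}\label{eq:compare}
G^+-G\ge h(\|a_i^+\|_{B^{-1}})-h(\|a_i\|_{B^{-1}}).
\end{equation}

\textbf{Newton move.}
Substituting \eqref{eq:newton} shows that $r^\star$ is balanced, and hence so is every point of the segment $[r,r^\star]$. Take the point $x$ of \eqref{eq:newton} in \eqref{eq:E}. Because $s_i(x)=-\beta w_ir_i^\star$, on balanced offsets $E$ equals a constant plus $\frac\beta2\sum_iw_i(r_i-r_i^\star)^2$. The move therefore preserves validity and does not increase $E$. It changes no other term of $\Psi$, and it does not affect \eqref{eq:settled}.

\textbf{Landmark step.}
Here $\delta\le|r_i|\le2\delta$. The Lagrangian does not change, so the state stays valid and
\[
E-E^+=\frac\beta2w_ir_i^2\ge8|r_i|w_i .
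\]
Put $c=1+r_i$. The $i$th term of $\cM(H)$ is multiplied by $c^2h(\tau_i)/h(c\tau_i)$, which lies between $c$ and $c^2$ and hence in $[\frac12,\frac32]$. By \eqref{eq:settled}, $\frac13H\preceq\cM^+(H)\preceq3H$. Lemma~\ref{lem:lewis}(iii) then gives $\|a_i\|_{B^{-1}}\le3\tau_i\le\frac92w_i$. As $h$ is $1$-Lipschitz, \eqref{eq:compare} yields $G^+-G\ge-\frac92|r_i|w_i$. Moreover,
\[
g^+-g=\frac12\log\Big(1+\frac{(c^2-1)\tau_i^2}{w_i}\Big)\le\frac98\,|c^2-1|\,w_i\le3|r_i|w_i .
\]
Altogether, $\Psi^+-\Psi\ge(8-\frac{45}8-\frac34)|r_i|w_i\ge\delta\sigma=2^{-46}$.

In the last two cases, a Newton move has taken place and has ended with $\|r\|_\infty<\delta$. It must then have reached $r^\star$, so
\begin{equation}\label{eq:centered}
s_i(x)=-\beta w_ir_i\quad\text{and}\quad|r_i|<\delta\qquad\text{for all }i .
\end{equation}
Consequently, if $s_i$ and $w_i$ are kept and $r_i$ changes by $\Delta_i$, the $i$th bracket in \eqref{eq:E} at this $x$ grows by exactly $\frac\beta2w_i\Delta_i^2$.

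\textbf{Matrix step.}
Let $\theta=\gamma/16$ and $S=S(x)$. The matrix $X^+$ is a convex combination of $X$ and $X+U-V$. By Lemma~\ref{lem:probe} and concavity, $X^+\succ0$ and $\phi_S(X^+)-\phi_S(X)\ge\theta k/12$. The vector computed by \reb{} is $v=\frac\theta k\cA(U-V)$, and the condition for this step gives $\|v\|_{H^{-1}}\le32\theta=2\gamma$. By Lemma~\ref{lem:reb} and \eqref{eq:settled}, balance is restored and each offset changes by at most $3\gamma\le\delta$. The new state is thus valid. The terms $G$ and $g$ do not change, and Lemma~\ref{lem:reb} with \eqref{eq:E} gives
\[
E^+-E=\frac\beta2\|v\|_{H^{-1}}^2+\frac1k\ip{X^+-X}S .
\]
Hence
\[
\Psi^+-\Psi=\frac1k\big(\phi_S(X^+)-\phi_S(X)\big)-\frac\beta2\|v\|_{H^{-1}}^2\ge\frac\gamma{192}-\frac\gamma{512}\ge\frac\gamma{512}.
\]

\textbf{Insertion step.}
Lowering $\bar z$ affects neither validity nor $\Psi$. The inserted cut $s=a^\top(\cdot)-b$ has $a\ne0$ and $s(x)\le\|a\|_{H^{-1}}/32$. Indeed, $s(x)\le0$ for a box or objective cut, while for a spectral cut $s(x)\le k/2$ by Lemma~\ref{lem:probe} and $\|a\|_{H^{-1}}\ge16k$. After scaling,
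\[
\|a\|_{H^{-1}}=\gamma\qquad\text{and}\qquad s(x)\le\gamma/32 .
\]

\emph{The index $\ell$ exists.} If $\tau_i>\sigma$, then $w_i\le2h_i\le3\tau_i$, and so $\tau_i^2/w_i>\sigma/3$. This cannot hold for all $i$, because $\sum_i\tau_i^2/w_i=d<N\sigma/3$. So some $\ell$ has $\tau_\ell\le\sigma$, and for it $\sigma\le w_\ell\le2h_\ell\le3\sigma$.

\emph{Validity.} Since $\tau_\ell^2/w_\ell\le\sigma$, we have
\[
(1-\sigma)H\preceq H^+\preceq H+aa^\top/\gamma .
\]
In particular the new normals span $\R^d$, and $\|u\|_{(H^+)^{-1}}\le\frac43\|u\|_{H^{-1}}$ for all $u$. The vector computed by \reb{} is $v=a-(1+r_\ell)a_\ell$, so $\|v\|_{(H^+)^{-1}}\le\frac43(\gamma+2\sigma)\le2\gamma$. By \eqref{eq:settled} and $w_\ell^+=\gamma$, we have $\|a_i^+\|_{(H^+)^{-1}}\le2w_i^+$ for all $i$. Lemma~\ref{lem:reb} now shows that balance is restored and that the corrections $\Delta_i$ satisfy
\[
|\Delta_i|\le4\gamma\le\delta\qquad\text{and}\qquad\frac\beta2\sum_iw_i^+\Delta_i^2\le2\beta\gamma^2=\frac\gamma{512}.
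\]
The new state is therefore valid.

\emph{The change of $E$.} Use \eqref{eq:E} at $x$ for both states. For $i\ne\ell$, the bracket grows by $\frac\beta2w_i\Delta_i^2$. By \eqref{eq:centered}, the old $\ell$th bracket equals $-\beta w_\ell r_\ell(1+r_\ell/2)\ge-2\beta\delta\cdot3\sigma=-96\sigma$. The new one equals $(1+\Delta_\ell)s(x)+\frac\beta2\gamma\Delta_\ell^2\le\frac\gamma{16}+\frac\beta2w_\ell^+\Delta_\ell^2$. Hence
\[
E^+-E\le\frac\gamma{512}+\frac\gamma{16}+96\sigma .
\]

\emph{The changes of $G$ and $g$.} We have $\cM^+(H)=\cM(H)-a_\ell a_\ell^\top/h_\ell+aa^\top/h(\gamma)$. The subtracted term is at most $\sigma H$ and the added term is at most $\gamma H$ in the semidefinite order. By \eqref{eq:settled}, $\frac13H\preceq\cM^+(H)\preceq3H$. Lemma~\ref{lem:lewis}(iii) and \eqref{eq:compare} then give
\[
G^+-G\ge\frac\gamma3-h(3\sigma)\ge\frac\gamma3-4\sigma .
\]
The upper bound on $H^+$ gives $g^+-g\le\frac12\log(1+\gamma)+\frac12(\gamma+\sigma^2/\gamma)\le\gamma+\sigma$.

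Combining the three estimates,
\[
\Psi^+-\Psi\ge\frac54\Big(\frac\gamma3-4\sigma\Big)-\frac14(\gamma+\sigma)-\frac\gamma{512}-\frac\gamma{16}-96\sigma\ge\frac\gamma{10}-102\sigma\ge\frac\gamma{16}.
\]

Every iteration performs exactly one reweighting, landmark, matrix or insertion step, possibly preceded by a Newton move. In each case the gain is at least $2^{-46}$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:range}}

\begin{proof}
\textbf{The initial state.}
We have $\frac1k\cA(X)=(c_1,\dots,c_m,1)$ with $|c_j|\le1$, and the normals of the initial cuts sum to the negative of this vector. So the state is balanced, and the other conditions for validity are immediate. It is sound because $f(0)\le1$.

The matrix $H$ is diagonal with entries in $[1,\frac52]$, so $g\le\frac d2\log\frac52+\frac d2+2d+N\sigma\le7d$. The normals along each coordinate axis have total length at least $1$. For $Y=B^{-1}$, Hadamard's inequality therefore gives
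\[
F(B)\ge\sum_{j=1}^d\big(\sqrt{Y_{jj}}-\log\sqrt{Y_{jj}}\big)\ge0,
\]
and so $G\ge0$. Next, $E=\Gamma=2m+1-\tr(C)/n\le2d$. Finally, $1\le n/k\le d$ gives $\frac1k\log\det X=-\frac nk\log\frac nk\ge-d\log d$. Inserting these bounds in \eqref{eq:psi} yields $\Psi\ge-4d-d\log d$.

\textbf{The upper bound.}
Consider a valid and sound state with $\Gamma>\eps t$, and note that $\Gamma>0$. Let $P=\max\{1,8d\Gamma/\eps\}$. By Lemma~\ref{lem:cert}, $\sum_i\|a_i\|\le P$ and $\tr X\le kt\le nP$. Hence
\[
G\le F(P^2I)\le d\log P+1+N\sigma\le d\log P+5d,
\]
and, by the inequality of arithmetic and geometric means,
\[
\frac1k\log\det X\le\frac nk\log\frac{\tr X}n\le d\log P .
\]
Since $G\le g$ and $E\ge\Gamma$, we obtain $\Psi\le2d\log P+5d-\Gamma$. If $P=1$, the claim follows at once. Otherwise we use that $2d\log(8d\Gamma/\eps)-\Gamma$ is maximized over $\Gamma>0$ at $\Gamma=2d$, where it is less than $2d\log(16d^2/\eps)$.
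\end{proof}

\section{Helper Lemmas}

\begin{lemma}[Rebalancing]\label{lem:reb}
Let $w_i>0$, $H=\sum_ia_ia_i^\top/w_i\succ0$, $v\in\R^d$, and $\Delta_i=-a_i^\top H^{-1}v/w_i$. Then
\[
\sum_i\Delta_ia_i=-v,\qquad\sum_iw_i\Delta_i^2=\|v\|_{H^{-1}}^2,\qquad|\Delta_i|\le\frac{\|a_i\|_{H^{-1}}}{w_i}\,\|v\|_{H^{-1}} .
\]
\end{lemma}

\begin{proof}
The two identities follow from the definition of $H$, and the inequality is Cauchy--Schwarz.
\end{proof}

\begin{lemma}[From a norm to a Rayleigh quotient]\label{lem:two}
Let $D$ be symmetric and $D\xi\ne0$. Put $u_1=\xi/\|\xi\|$, $u_2=D\xi/\|D\xi\|$ and $\nu=\|D\xi\|/\|\xi\|$. Then at least one of the vectors $u_\pm=u_1\pm u_2$ is non-zero and satisfies $|u_\pm^\top Du_\pm|\ge\nu\|u_\pm\|^2$.
\end{lemma}

\begin{proof}
We have $u_+^\top Du_+-u_-^\top Du_-=4u_2^\top Du_1=4\nu$ and $\|u_+\|^2+\|u_-\|^2=4$. If every non-zero vector among $u_\pm$ violated the inequality, the first expression would be strictly less than $4\nu$.
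\end{proof}

\end{document}
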